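# Smoothness and non-analyticity of rotating vortex patches at stagnation points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the boundary of a rotating vortex patch of arbitrary topology is $C^\infty$ as soon as it is $C^{1+\alpha}$, and that it is real analytic except possibly at finitely many degenerate stagnation points. The exception does occur: we construct connected rotating patches whose boundary is $C^\infty$ but not real analytic.

**Contents.** 1. Introduction. 2. The equation of V-states and some tools. 3. Smoothness of the boundary. 4. V-states with non-analytic boundary.

## 1. Introduction

The vorticity $\omega$ of a planar ideal fluid obeys

$$\partial_t\omega+v\cdot\nabla\omega=0,\qquad v=\nabla^\perp\Delta^{-1}\omega .$$

If $\omega$ is initially the characteristic function of a bounded open set $D$, Yudovich's theory gives a unique global solution of the form $\chi_{D_t}$, called a vortex patch. We assume that $\partial D$ consists of finitely many disjoint Jordan curves of class $C^{1+\alpha}$, $0<\alpha<1$, with $D$ on exactly one side of each. By a theorem of Chemin [Ch], the evolution preserves this class. The patch is a V-state if $D_t=e^{it\Omega}D$ for some real $\Omega$.

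Discs, annuli and Kirchhoff's ellipses are V-states. Burbea [Bu] found simply connected examples with any order of symmetry. Doubly connected ones were obtained in [HHMV], and rotating configurations with many holes in [BCGHM] and [XZ].

Rigid rotation is known to improve the boundary. Hmidi, Mateu and Verdera [HMV] showed that Burbea's patches near the disc are $C^\infty$, and Castro, Córdoba and Gómez-Serrano [CCG] showed that they are analytic. Hassainia, Masmoudi and Wheeler [HMW] removed the smallness assumption. In a simply connected patch with $\Omega\ne1/2$, Hopf's lemma excludes boundary *stagnation points*, that is, points at rest in the rotating frame. The theory of Kinderlehrer, Nirenberg and Spruck [KNS] then gives analyticity.

Wang, Zhang and Zhou [WZZ] studied Lipschitz patches and found right-angle corners at the stagnation points. Such corners were constructed in [HTZ]. The blow-up analysis in [WZZ] uses that the stream function, normalized to vanish on the boundary, has in $D$ the sign dictated by the maximum principle.

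This sign can fail when $D$ has holes, and a smooth boundary may then carry stagnation points. For instance, the whole outer circle of the annulus $b<|z|<1$ is at rest when $\Omega=(1-b^2)/2$. The free boundary problem is not elliptic at such points and the arguments above do not apply. This leaves the question of whether every V-state has analytic, or even $C^\infty$, boundary.

We answer both parts. In section 3 we prove that the boundary is always $C^\infty$. Each boundary curve is either entirely at rest or carries finitely many stagnation points, and analyticity can fail only where the relative velocity has an isolated zero of order at least two. In section 4 we show that this is sharp. For each $N\ge10$ there is a connected V-state with $N$ holes whose boundary fails to be analytic at exactly $N$ points, all of them stagnation points of order two.

The finiteness argument owes its general plan to Sakai's work on Schwarz functions [Sa] and to the treatment of branch points by De Philippis, Spolaor and Velichkov [DSV]. Detecting an exponentially small obstruction near a complex singularity, as we do in section 4, is an idea familiar from Kruskal and Segur [KS].

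The letter $C$ denotes positive constants whose value may vary. We write $z=x+iy$ and identify vectors with complex numbers.

## 2. The equation of V-states and some tools

The Cauchy transform of a bounded set $E$ is

$$\mathcal C_E(z)=\frac1\pi\int_E\frac{dA(\xi)}{z-\xi}.$$

It is continuous, it is holomorphic off $\overline E$, and $\bar z-\mathcal C_E$ is holomorphic in the interior of $E$. Put $a=2\Omega$ and

$$\Psi(z)=\frac a4|z|^2-\frac1{2\pi}\int_D\log|z-\xi|\,dA(\xi),\qquad V=4\partial\Psi=a\bar z-\mathcal C_D .$$

Up to sign, $\Psi$ is the stream function in the rotating frame, and $\Delta\Psi=a-\chi_D$. The set $D$ is a V-state precisely when $\Psi$ is constant on each boundary curve, that is,

$$\operatorname{Re}(V\,dz)=0\quad\text{along }\partial D. \tag{1}$$

This leads to a local problem. An open arc $\Gamma$ of class $C^{1+\alpha}$ divides a domain $U$ into two parts $U_\pm$, and

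$$\psi\in C^1(U),\qquad \Delta\psi=\omega_\pm\ \text{ in }U_\pm,\qquad \psi=0\ \text{ on }\Gamma, \tag{2}$$

where $\omega_+\neq\omega_-$ are real constants. Let $\tau$ be the unit tangent for which $n=i\tau$ points into $U_+$. We have

$$\nabla\psi=\sigma n\ \text{ on }\Gamma,\qquad 4\partial\psi=\omega_\pm\bar z-F_\pm(z)\ \text{ in }U_\pm, \tag{3}$$

with $\sigma$ real and $F_\pm$ holomorphic. The stagnation points are the zeros of $\sigma$.

Two classical facts will be used repeatedly.

**(A)** If $\Gamma$ is $C^{j+\alpha}$, $j\ge1$, then $\psi$ is $C^{j+1+\alpha}$ up to $\Gamma$ from each side. The local bounds depend only on $\omega_\pm$, the norm of $\Gamma$ and $\sup|\nabla\psi|$. Indeed, $\nabla\psi$ is a harmonic function plus the single layer potential of $(\omega_+-\omega_-)n$, to which the Schauder estimates of [Mi] apply. In particular $\nabla\psi$ is locally Lipschitz.

**(B)** If some $S$ is holomorphic in $U_+$, continuous up to $\Gamma$ and equal to $\bar z$ on $\Gamma$, then $\Gamma$ is analytic. To see this, let $\Phi$ map an upper half-disc conformally into $U_+$, taking the diameter into $\Gamma$. By Kellogg's theorem [P], $\Phi$ is $C^{1+\alpha}$ up to the diameter and $\Phi'\ne0$ there. The function $\overline{S(\Phi(\bar\zeta))}$ continues $\Phi$ across the diameter.

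We also need expansions of Cauchy integrals at a point.

**Lemma 1.** *Let $\gamma>0$ be a non-integer and let $m$ be a compactly supported complex measure with $|m|(\{|\xi|<r\})\le Cr^{\gamma+1}$ for all $r$. There is a polynomial $p$ of degree less than $\gamma$ such that*

$$\Big|\int\frac{dm(\xi)}{\xi-z}-p(z)\Big|\le C|z|^\gamma+C\int_{|\xi-z|<|z|/2}\frac{d|m|(\xi)}{|\xi-z|}.$$

*Proof.* Let $l=\lceil\gamma\rceil$. Subtracting $\sum_{j<l}z^j\xi^{-j-1}$ from the kernel leaves $z^l\xi^{-l}(\xi-z)^{-1}$. Outside the disc $|\xi-z|<|z|/2$, sum over dyadic annuli, using $l-1<\gamma<l$. $\square$

If $dm=e(x)\,dx$ on the real axis and $|e(x)|\le C|x|^\gamma$, the error in Lemma 1 is $O(|z|^\gamma\log(1/|z|))$ near $0$ in each region $\{y\ge|z|^M\}$, $M>1$. We pass to the boundary by the following remark, proved by comparing $z$ with $z+2i|z|^M$ for large $M$.

**(C)** A function that is Hölder continuous in a closed upper half-disc, and is $O(|z|^\gamma\log(1/|z|))$ in each of these regions, is $O(|z|^{\gamma'})$ for every $\gamma'<\gamma$.

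Finally, section 4 relies on a parametric form of Schauder's fixed point theorem ([Br]; see also [SS]).

**Browder's Theorem.** *Let $\mathcal K$ be a nonempty compact convex subset of a Banach space, $I$ a compact interval, and $T:I\times\mathcal K\to\mathcal K$ continuous. Then $\{(\mu,u):T(\mu,u)=u\}$ has a connected subset which projects onto $I$.*

## 3. Smoothness of the boundary

**Theorem 1.** *Suppose that (2) holds. Then $\Gamma$ is $C^\infty$, and one of the following occurs.*

1. *The function $\sigma$ vanishes identically and $\Gamma$ is analytic.*
2. *The zeros of $\sigma$ are isolated and of finite order, and $\Gamma$ is analytic except possibly at the zeros of order at least two.*

*In particular, the boundary of every V-state of class $C^{1+\alpha}$ is $C^\infty$, and is analytic outside a finite set.*

We work near $0\in\Gamma$. We assume that $\Gamma$ is the graph $y=h(x)$, with $h(0)=h'(0)=0$, and that $U_+$ lies above it. After a half turn we may assume $\omega_+\ne0$. We regard $\sigma$ as a function of $x$; by (A) it is $C^1$.

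If $\sigma$ vanishes near $0$, then (B) applies with $S=F_+/\omega_+$. We exclude this case from now on.

If $\sigma(0)=0$, differentiating $\nabla\psi=\sigma n$ at $0$ and using (A) gives

$$\psi=bxy+\tfrac12\omega_\pm y^2+O(|z|^{2+\alpha})\quad\text{in }U_\pm,\qquad b=\sigma'(0). \tag{4}$$

This expansion may be differentiated twice.

### 3.1. Regular points and simple stagnation points

**Lemma 2.** *If $\sigma(0)\neq0$ or $\sigma'(0)\neq0$, then $\Gamma$ is analytic near $0$.*

*Proof.* Let $U_-^*=\{w:\bar w\in U_-\}$ and

$$A(z,w)=\omega_+w-F_+(z),\qquad B(z,w)=\omega_-z-\overline{F_-(\bar w)} .$$

The vector field $(B,-A)$ is holomorphic in $U_+\times U_-^*$ and extends to a real $C^1$ field near the origin. By (3), its value at $(z,\bar z)$, $z\in\Gamma$, is $2i\sigma(\tau,\bar\tau)$.

Parametrize $\Gamma$ by arc length as $\xi(s)$, with $\xi(0)=0$. Let $Z(s,t)=(z(s,t),w(s,t))$ be the orbit starting at $(\xi(s),\overline{\xi(s)})$. For $\sigma t>0$ it enters $U_+\times U_-^*$. As long as it stays there, $\partial_sZ$ and $\partial_tZ$ solve the same complex linear variational equation, and so

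$$\partial_tZ=2i\sigma(\xi(s))\,\partial_sZ .$$

Thus $w$ is locally a holomorphic function $S$ of $z$ wherever $\partial_sz\ne0$, and $S=\bar z$ on $\Gamma$. If $\sigma(0)\ne0$ we conclude by (B).

Now let $\sigma(0)=0$ and $b\ne0$. By (4), the linear parts of $A$ and $B$ are

$$\omega_+(w-z)-2ibz\qquad\text{and}\qquad\omega_-(z-w)+2ibw .$$

Hence, as $s\to0$, both $Z/s$ and $\partial_sZ$ tend to $e^{2ibt}(1,1)$, in $C^1$ with respect to $t$ on bounded intervals.

For small $s>0$ and $0<2bt\le3\pi/4$ the orbit therefore stays in $U_+\times U_-^*$. Moreover $\log z(s,t)$ is $C^1$-close to $\log s+2ibt$ as a function of $(\log s,t)$. We obtain a holomorphic function $S_1=z+o(|z|)$ on the part of $U_+$ near $0$ where $\arg z<2\pi/3$, equal to $\bar z$ on the right half of $\Gamma$. Negative $s$ gives in the same way a function $S_2$ on the part where $\arg z>\pi/3$.

Both functions solve $S'=-(A/B)(z,S)$. For $z=iy$ and $w=z+o(|z|)$ we have

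$$-\partial_w(A/B)=\frac1z\Big(-1+i\,\frac{\omega_+-\omega_-}{2b}+o(1)\Big).$$

Unless $S_1=S_2$, it follows that $|S_1-S_2|(iy)=y^{-1+o(1)}$ as $y\to0$, which is absurd. So the two functions glue, and (B) applies. $\square$

### 3.2. Stagnation points have finite order

In the rest of the section $\sigma(0)=\sigma'(0)=0$, so that $\sigma=O(|x|^{1+\alpha})$.

**Lemma 3.** *There are an integer $k\ge2$, numbers $c\ne0$ and $\beta\in(0,\alpha)$, and a real analytic function $P$ such that*

$$\sigma(x)=cx^k+O(|x|^{k+\beta}),\qquad h(x)=P(x)+O(|x|^{k+\beta}). \tag{5}$$

*Proof.* The exponent $\beta$ may decrease from line to line. If $\omega_-=0$, transplant $\psi$ from $U_-$ to a half-disc and reflect it. The first expansion then follows from Kellogg's theorem.

Suppose $\omega_-\ne0$. The maps

$$T_\pm(z)=\overline{F_\pm(z)}/\omega_\pm=z-2\nabla\psi(z)/\omega_\pm$$

are antiholomorphic in $U_\pm$. By (4) they extend to $C^{1+\alpha}$ diffeomorphisms near $0$ whose differential at $0$ is complex conjugation. Consider the holomorphic function

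$$f(z)=T_-(T_+(z))-z,\qquad z\in U'=U_+\cap T_+^{-1}(U_-).$$

Near $0$, the set $U'$ lies above the maximum of two $C^{1+\alpha}$ graphs tangent to the real axis. This maximum is a Lipschitz graph with slope $O(|x|^\alpha)$.

Each $z'\in\Gamma$ near $0$ determines a point $z\in\partial U'$. It is $z=z'$ if $\sigma(z')/\omega_+\ge0$, and $z=T_+^{-1}(z')$ otherwise. All points of $\partial U'$ near $0$ arise in this way. Since $T_\pm(z')=z'-2\sigma n/\omega_\pm$, Taylor's formula gives in both cases

$$z=z'+O(|\sigma(z')|),\qquad f(z)=2\Big(\frac1{\omega_+}-\frac1{\omega_-}\Big)\sigma(z')\big(i+O(|z'|^\alpha)\big). \tag{6}$$

So the boundary values of $f$ are almost purely imaginary, whatever the zeros and sign changes of $\sigma$ may be.

Modify the Lipschitz graph away from $0$ so that its slope is small and compactly supported. Let $\Phi$ map the upper half-plane conformally onto the region above it, fixing $0$ and $\infty$. Then $\arg\Phi'$ is the Poisson integral of the tangent angle [K]. As this angle is small, $\Phi$ is locally Hölder continuous of order $1/2$. The boundary values of $\arg\Phi'$ are therefore $O(|x|^{\alpha/2})$. We apply Lemma 1 to $\log\Phi'$, integrate along rays and use (C), obtaining

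$$\Phi(\zeta)=c_1\zeta+O(|\zeta|^{1+\beta}),\qquad c_1\neq0 .$$

By (6), for real $x$ near $0$ we have $f(\Phi(x))\in ie^{i\theta(x)}\mathbb R$. Here $\theta$ is measurable, small, compactly supported and $O(|x|^{\alpha/2})$. Set

$$\Theta(\zeta)=\frac1\pi\int\frac{\theta(s)}{s-\zeta}\,ds .$$

Zygmund's theorem on conjugates of bounded functions [G, Chapter III] says that $e^{-\Theta}$ is locally in the Hardy class $H^2$ when $\|\theta\|_\infty<\pi/4$. The function $-ie^{-\Theta}f\circ\Phi$ has real boundary values near $0$, so it extends holomorphically across the axis.

This function is not identically zero, by (6). Let $k$ be the order of its zero at $0$. Lemma 1 applied to $\Theta$, followed by (C), gives

$$f(\Phi(\zeta))=c_2\zeta^k+O(|\zeta|^{k+\beta}),\qquad c_2\neq0 .$$

Now (6) yields the first expansion in (5). Necessarily $k\ge2$.

For the second expansion let $\Phi$ be the map in (B). By (3) and the first expansion,

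$$\overline{\Phi(x)}-F_+(\Phi(x))/\omega_+=c_3x^k+e(x),\qquad e(x)=O(|x|^{k+\beta}).$$

Consider the function equal to $F_+\circ\Phi/\omega_+$ above the axis and to $\overline{\Phi(\bar\zeta)}-c_3\zeta^k$ below it. Its jump is $-e$, so near $0$ it is a Cauchy integral of $e$ plus a holomorphic function. By Lemma 1 and (C), $\Phi$ differs from a polynomial by $O(|\zeta|^{k+\beta})$. This polynomial maps a real interval onto the required analytic graph. $\square$

### 3.3. Improving the order of contact

We fix $\beta$ irrational in (5). Say that an analytic graph $y=P(x)$ has *contact $\gamma$* with $\Gamma$ if, for small $x$ and $r$,

$$|h-P|\le C|x|^{k+\beta}\qquad\text{and}\qquad\int_{-r}^r|h-P|^2dx\le Cr^{2\gamma+1}.$$

Since $|h-P|$ is comparable to the distance between the curves, this notion is invariant under conformal changes of variable tangent to the identity. Lemma 3 provides contact $k+\beta$.

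**Lemma 4.** *Let $\gamma\ge k+\beta$ be a non-integer. If some analytic graph has contact $\gamma$ with $\Gamma$, then some analytic graph has contact $\gamma+\beta/2$.*

*Proof. Step 1: expansions of $\psi$.* Straighten the analytic graph conformally. In the new variables $\Gamma$ is a graph $y=\eta(x)$, and $\Delta\psi=\omega_\pm J$ with $J$ analytic and $J(0)=1$. Let $\mathcal L$ be the region between $\Gamma$ and the axis. Since $\nabla\psi$ is Lipschitz and $\eta=O(|x|^{k+\beta})$,

$$|\nabla\psi|\le C|x|^k,\qquad \partial_y\psi=cx^k\big(1+O(|x|^\beta)\big)\quad\text{in }\overline{\mathcal L}. \tag{7}$$

In each half-plane $\pm y\ge0$, near $0$, let $\psi_0$ be the analytic solution of $\Delta\psi_0=\omega_\pm J$ with zero Cauchy data on the axis. Then $\varphi=\psi-\psi_0$ has Lipschitz gradient and

$$\Delta\varphi=(\omega_+-\omega_-)J\,(\chi_{\{y>\eta\}}-\chi_{\{y>0\}}). \tag{8}$$

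This measure has mass $O(r^{\gamma+1})$ in $|z|<r$, and it is supported where $|y|\le C|x|^{k+\beta}$. Lemma 1 applied to $\partial\varphi$ gives a harmonic polynomial $H$, with $H(0)=0$, such that

$$\nabla(\varphi-H)=O(|z|^\gamma)\ \text{ for }|y|\ge|x|/2,\qquad \nabla(\varphi-H)=o(|z|^k)\ \text{ as }z\to0 . \tag{9}$$

A one-sided expansion is more accurate. The odd function $\varphi^o(x,y)=\operatorname{sgn}(y)\varphi(x,|y|)$ satisfies $\Delta\varphi^o=\partial_ym$, where

$$m=2\psi(x,0)\,\delta_{\{y=0\}}-\Big(\int_{|y|}^\infty\Delta\varphi(x,s)\,ds\Big)dA .$$

This measure is supported in $|y|\le|\eta(x)|$. By (7), its mass in $|z|<r$ is at most

$$C\int_{-r}^r\big(|x|^k|\eta|+\eta^2\big)\,dx\le Cr^{k+\gamma+1}.$$

Up to a harmonic function, $\varphi^o$ equals $\frac1{2\pi}\operatorname{Im}\int(\xi-z)^{-1}dm(\xi)$. We apply Lemma 1, and argue likewise in the lower half-plane. We obtain harmonic polynomials $H_\pm$, odd in $y$ and of degree less than $k+\gamma$, with

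$$|\varphi-H_\pm|+|z|\,|\nabla(\varphi-H_\pm)|\le C|z|^{k+\gamma}\quad\text{for }\pm y\ge|x|. \tag{10}$$

The gradient bound comes from interior estimates in a larger cone. By (9), $H_\pm-H=O(|z|^{\gamma+1})$.

*Step 2: we may assume $H_+=H_-$.* Let $\psi_\pm$ be the analytic germ equal to $\psi_0+H_\pm$ for $\pm y\ge0$, and let $Q=\psi_+-\psi_-$. Then

$$Q(x,0)=0,\qquad\partial_yQ(x,0)=O(|x|^\gamma),\qquad\partial_y^2Q(0)=\omega_+-\omega_-\ne0 .$$

So $\{\partial_yQ=0\}$ is an analytic graph $y=O(|x|^\gamma)$, and it also has contact $\gamma$ with $\Gamma$. On it, $\nabla Q=O(|x|^{2\gamma-1})=O(|x|^{k+\gamma-1})$.

Repeat Step 1 with this graph. By (10), the old and new germs $\psi_+$ agree up to $O(|z|^{k+\gamma})$ in an open cone. Being analytic, they agree to that order in a full neighborhood of $0$. The same holds for $\psi_-$. Hence the new polynomials satisfy $\partial_y(H_+-H_-)(x,0)=O(|x|^{k+\gamma-1})$. In view of their degree and parity, they are equal.

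We now add $H_+$ to $\psi_0$ and subtract it from $\varphi$. Equation (8) still holds and $\psi_0$ still vanishes on the axis. Moreover

$$|\nabla\varphi|\le C|z|^{k+\gamma-1}\ \text{ for }|y|\ge|x|,\qquad \partial_y\psi_0(x,0)=cx^k+O(|x|^{k+1}). \tag{11}$$

The second statement follows from (7) and (9), because $\partial_y\psi_0(x,0)$ is a polynomial.

*Step 3: an integral identity.* Fix a small $\delta>0$ and let $\mathcal T$ be the triangle $|y|<x<\delta$. For small $r>0$ put

$$X(z)=z^ke^{-z/r}.$$

We have $2\bar\partial\big(X(\partial\varphi)^2\big)=X\,\partial\varphi\,\Delta\varphi$ and $2\operatorname{Re}(X\partial\varphi)=X\cdot\nabla\varphi$. Green's formula and (11) give

$$\Big|\int_{\mathcal T}(X\cdot\nabla\varphi)\,\Delta\varphi\,dA\Big|\le C\int_{\partial\mathcal T}|X||\nabla\varphi|^2\,|dz|\le Cr^{3k+2\gamma-1}.$$

Insert (8) and $\varphi=\psi-\psi_0$. The field $J\psi X$ has no flux through $\Gamma$, where $\psi=0$, nor through the axis, where $X$ is real. Its flux through $x=\delta$ is exponentially small. Integrating by parts, we get

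$$\int_0^\delta\!\!\int_0^{\eta(x)}\big[\psi\operatorname{div}(JX)+JX\cdot\nabla\psi_0\big]\,dy\,dx=O(r^{3k+2\gamma-1}). \tag{12}$$

Let $M(x)=x^k(1+x/r)^2e^{-x/r}$. In $\mathcal T$ we have $|X^{(j)}|\le Cx^{-j}M$ for $j\le2$. From (7), (11) and $|y|\le Cx^{k+\beta}$ we find, in $\mathcal L\cap\mathcal T$,

$$\psi\operatorname{div}(JX)=2cx^kX'(x)(y-\eta)+O\big(x^{k-1+\beta}M|\eta|\big),$$

$$JX\cdot\nabla\psi_0=c\big(kx^{k-1}X(x)+x^kX'(x)\big)y+O\big(x^{k-1+\beta}M|\eta|\big).$$

After integration in $y$ the main terms add up to

$$\frac c2\,x^{k-1}(kX-xX')\,\eta^2=\frac c{2r}\,x^{2k}e^{-x/r}\eta^2,$$

which has a fixed sign. By the contact hypothesis and a dyadic decomposition, the errors contribute $O(r^{2k+2\gamma+\beta})$ to (12). Therefore

$$\int_r^{2r}\eta^2dx\le C\big(r^{2\gamma+1+\beta}+r^{2\gamma+k}\big)\le Cr^{2\gamma+1+\beta},$$

where we used $k\ge2$. The same argument applies for $x<0$. Summing over dyadic intervals finishes the proof. $\square$

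### 3.4. End of the proof of Theorem 1

By Lemma 4 there are analytic graphs $P$ with arbitrarily large contact $\gamma$. We combine this with crude bounds on derivatives.

Take $z_1\in\Gamma$ with $|z_1|\approx r$. Let $\ell$ be a small fixed multiple of $r^k$, and consider $\ell^{-2}\psi(z_1+\ell z)$ in the unit disc. By (5), its gradient is bounded above and below, uniformly in $r$. Its interface is uniformly $C^{1+\alpha}$. Using (A) and the implicit function theorem alternately, we bound this interface in every $C^j$. Scaling back,

$$|h^{(j+1)}(x)|\le C_j|x|^{-kj},\qquad x\neq0 .$$

On $[r,2r]$ we have the elementary inequality

$$\|u^{(j)}\|_\infty\le C_j\big(s^{-j-1/2}\|u\|_{L^2}+s\|u^{(j+1)}\|_\infty\big),\qquad0<s\le r.$$

Take $u=h-P$, $s=r^{kj+1}$ and $\gamma$ large, and do the same on $[-2r,-r]$. The derivatives of $h-P$ up to any prescribed order then tend to zero at the origin. Hence $h$ is $C^\infty$.

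Finally, by Lemma 3, a zero of $\sigma$ is either isolated and of finite order, or interior to the zero set. The interior of the zero set is thus open and closed in $\Gamma$. Together with Lemma 2 this gives the stated alternative. $\square$

## 4. V-states with non-analytic boundary

**Theorem 2.** *For each integer $N\ge10$ there is a connected V-state with $N$ holes whose boundary is $C^\infty$ and fails to be real analytic at exactly $N$ points. These are stagnation points of order two on the outer boundary curve. The patch has the symmetries of a regular $N$-gon, and its outer curve can be taken arbitrarily close to a circle in $C^5$.*

*Outline of the proof.* We remove from the unit disc $N$ small holes of total area about $\pi\mu$. We choose the angular velocity so that the relative velocity on the outer curve $\Gamma$ just reaches zero. A fixed point argument produces a connected family of such V-states.

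Equation (1) then becomes a holomorphic differential equation, which can be continued from $\Gamma$ into $D$. If $\Gamma$ were analytic, its solution would satisfy a reality condition on an axis of symmetry. But in passing near a hole the solution acquires a nonzero term, whose argument on that axis is of size $1/\mu$. So the reality condition cannot hold throughout the family.

### 4.1. Two lemmas on the circle

From now on $H^s$ is the Sobolev space of $2\pi$-periodic functions and $\|\cdot\|$ is the $H^7$ norm. The Hilbert transform $\mathcal H$ is normalized by $\mathcal H\cos j\theta=\sin j\theta$. For small real $h$, let $B_h$ be the domain enclosed by $\gamma_h(\theta)=e^{i\theta+h(\theta)}$, and put $C[h]=\mathcal C_{B_h}\circ\gamma_h$.

The velocity along a patch boundary is as regular as the boundary itself. This gain of a derivative is the mechanism used in [HMV]. We need it in the following form.

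**Lemma 5.** *For each integer $s\ge2$, the map $h\mapsto C[h]$ is real analytic from a neighborhood of $0$ in $H^s$ into $H^s$. If $h$ is even with zero mean,*

$$\gamma_hC[h]=1+h-i\mathcal Hh+O(\|h\|_{H^s}^2).$$

*Proof.* Write $\gamma=\gamma_h$ and

$$\mathcal Su(\theta)=\text{p.v.}\,\frac1{2\pi i}\int_0^{2\pi}\frac{u(\theta')\,d\theta'}{\gamma(\theta')-\gamma(\theta)} .$$

Outside $B_h$, the functions $-\mathcal C_{B_h}$ and $-\mathcal C_{B_h}'$ are the Cauchy integrals over $\partial B_h$ of $\bar\xi\,d\xi$ and $d\bar\xi$. Plemelj's formula gives

$$C[h]=\tfrac12\bar\gamma-\mathcal S(\bar\gamma\gamma'),\qquad C[h]'=\tfrac12\bar\gamma'-\gamma'\,\mathcal S(\bar\gamma').$$

It therefore suffices to show that $\mathcal S$ depends analytically on $h$ as an operator on $H^{s-1}$.

Put $\xi=e^{i\theta'}$, $w=e^{i\theta}$ and $\gamma(\theta')=\xi+f(\xi)$. Expand the kernel in powers of $(f(\xi)-f(w))/(\xi-w)$. The divided difference of $\xi^j$ is a signed sum of $|j|$ monomials of total degree $j-1$. Also $\text{p.v.}\frac1{2\pi i}\int\xi^j(\xi-w)^{-1}d\xi=\pm w^j/2$.

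Hence the Fourier coefficients of the $l$-th term are dominated by the convolution of the absolute coefficients of $u/\xi$ with $l$ copies of those of $df/d\xi$. Since $H^{s-1}$ is an algebra, this term has norm at most $C(C\|f\|_{H^s})^l$. This proves analyticity.

For $h=t\cos j\theta$ the exterior expansion is $\mathcal C_{B_h}=z^{-1}+tz^{-j-1}+O(t^2)$. This gives the linear term. $\square$

The next lemma allows the coefficient $R$ to vanish.

**Lemma 6.** *Let $R\ge0$ be even, with $\|R\|$ small, and let $f\in H^7$ be odd. Then*

$$Ru'-\mathcal Hu=f$$

*has a unique even solution $u\in H^7$ with zero mean, and $\|u\|\le C\|f\|$ with $C$ absolute.*

*Proof.* The equation is equivalent to $u+\mathcal H(Ru')=\mathcal Hf$. Let $\Lambda=\mathcal H\partial_\theta$ and $w=\mathcal Hu$. The pointwise inequality $2w\Lambda w\ge\Lambda(w^2)$ of [CC] gives

$$\int u\,\mathcal H(Ru')=\int R\,w\Lambda w\ge\frac12\int w^2\Lambda R\ge-C\|R\|\,\|u\|_{L^2}^2 .$$

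This proves uniqueness. If $u\in H^8$, we apply the same inequality to $u^{(7)}$ and use

$$\|(Ru')^{(7)}-Ru^{(8)}\|_{L^2}\le C\|R\|\|u\|.$$

This yields $\|u\|\le C\|f\|$.

For small $\delta>0$, the map $u\mapsto(R+\delta)u'$ is an isomorphism from the even functions of zero mean in $H^8$ onto the odd functions in $H^7$. Between these spaces $\mathcal H$ is compact. By the Fredholm alternative, the equation with coefficient $R+\delta$ is solvable. Now let $\delta\to0$. $\square$

### 4.2. A connected family of V-states with stagnation points

Fix $N\ge10$. For small $\mu>0$ consider triples $(h,\kappa,\rho)$ such that:

- $h$ is even, $2\pi/N$-periodic and of zero mean, with $\|h\|\le M\mu$;
- $\kappa=\sum_{j\ge2}\kappa_j\cos j\theta$, with $\|\kappa\|\le M'\mu$;
- $0.6\le\rho\le0.8$.

The constants $M$ and $M'$ are chosen below, and $O$-terms may depend on them.

Put $r=\sqrt{\mu/N}$, $q=\rho^N$ and $E_0=\rho+rB_\kappa$. Let $E$ be the union of the $N$ rotations of $E_0$ by multiples of $2\pi/N$, and set $D=B_h\setminus\overline E$. If $d$ is the distance from $z$ to the centers of the holes, then

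$$\mathcal C_E(z)=\frac{\mu z^{N-1}}{z^N-q}+O(\mu^2/d)\qquad\text{for }d\ge2r. \tag{13}$$

Write $a=1-\varepsilon$. In $\overline{B_h}$ we have

$$V=F-\varepsilon\bar z,\qquad F=F_0+\mathcal C_E,\qquad F_0=\bar z-\mathcal C_{B_h}.$$

The function $F_0$ is holomorphic in $B_h$. By Lemma 5,

$$\gamma_hF_0(\gamma_h)=h+i\mathcal Hh+O(\mu^2)\quad\text{in }H^7. \tag{14}$$

We now define a new triple $(\tilde h,\tilde\kappa,\tilde\rho)$.

*The outer curve.* Choose $\varepsilon$ so that

$$R=\operatorname{Re}\big(\gamma_hV(\gamma_h)\big)=\operatorname{Re}\big(\gamma_hF(\gamma_h)\big)-\varepsilon|\gamma_h|^2$$

has minimum zero. Then $\varepsilon$ and $\|R\|$ are $O(\mu)$. On $\Gamma=\partial B_h$, equation (1) reads $Rh'=\operatorname{Im}(\gamma_hV(\gamma_h))$. Using Lemma 6, define $\tilde h$ by

$$R\tilde h'-\mathcal H\tilde h=\operatorname{Im}\big(\gamma_hV(\gamma_h)\big)-\mathcal Hh. \tag{15}$$

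By uniqueness, $\tilde h$ is $2\pi/N$-periodic. By (13) and (14), the right side has norm at most $C_N\mu+O(\mu^2)$. So we can fix $M$, depending only on $N$, such that $\|\tilde h\|\le M\mu$ for small $\mu$.

*The holes.* We rescale, as is usual in desingularizing point vortices [HM]. Put

$$V_0=V-\mathcal C_{E_0},\qquad w(\xi)=\big(V_0(\rho+r\xi)-V_0(\rho)\big)/r .$$

The number $V_0(\rho)$ is real. The $C^7$ norm of $w$ on $|\xi|\le2$ is at most $C(M)\mu+O(\mu^2)$. On $\partial E_0$ we have $V=V_0(\rho)+r(C[\kappa]+w\circ\gamma_\kappa)$. Define $\tilde\kappa$ and $\lambda\in\mathbb R$ by

$$\tilde\kappa'+\mathcal H\tilde\kappa+\lambda\operatorname{Re}\gamma_\kappa'=\kappa'+\mathcal H\kappa-\operatorname{Re}\big[(C[\kappa]+w\circ\gamma_\kappa)\gamma_\kappa'\big]. \tag{16}$$

When $\kappa=0$, the left side sends $\cos j\theta$ to $(1-j)\sin j\theta$, and $\lambda$ to $-\lambda\sin\theta$. So for small $\kappa$ it is an isomorphism onto the odd functions in $H^6$.

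By Lemma 5, the right side of (16) has $H^6$ norm at most $C(M)\mu+O(\mu^2)$, and it is odd by symmetry. We can thus fix $M'$ so that $\|\tilde\kappa\|\le M'\mu$ for small $\mu$. Also $\lambda=O(\mu)$.

*The position of the holes.* Let $\tilde\rho$ be the point of $[0.6,0.8]$ nearest to $\rho+(V_0(\rho)-r\lambda)/\mu$.

In the variables $(h/\mu,\kappa/\mu,\rho)$ we have defined a self-map of a fixed compact convex subset of $H^6\times H^6\times\mathbb R$. It is jointly continuous in these variables and $\mu$. Indeed, the coefficients and right sides of (15) and (16) are continuous in $H^5$, while the solutions are unique and bounded in $H^7$. For each small $\mu_0$, Browder's Theorem gives a connected set $\mathcal F$ of fixed points on which $\mu$ takes all values in $[\mu_0/10,\mu_0]$.

At a fixed point, (13)–(15) give $h=\mu\sum_{j\ge1}q^j\cos jN\theta+O(\mu^2)$ in $H^6$. Put

$$\mathcal P(\zeta)=\frac{\zeta}{\zeta-q}+\frac{q\zeta}{1-q\zeta},$$

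which is the Poisson kernel when $|\zeta|=1$. From (13), (14) and the maximum principle we obtain, in $C^5$,

$$F_0=\frac{\mu qz^{N-1}}{1-qz^N}+O(\mu^2),\qquad R=\mu\mathcal P(e^{iN\theta})-\varepsilon+O(\mu^2). \tag{17}$$

In particular $\varepsilon=\mu\mathcal P(-1)+O(\mu^2)$, where $\mathcal P(-1)=(1-q)/(1+q)$. It follows that

$$\frac{\rho V_0(\rho)}\mu=\frac{N-1}{2N}+\frac{q^2}{1-q^2}-\rho^2\,\frac{1-q}{1+q}+O(\mu).$$

Since $N\ge10$, we have $q<0.108$. The main term is therefore positive at $\rho=0.6$ and negative at $\rho=0.8$. As $r\lambda/\mu=O(\sqrt\mu)$, a fixed point cannot have $\rho$ at an endpoint. Hence $V_0(\rho)=r\lambda$.

Equations (15) and (16) now say exactly that (1) holds on $\Gamma$ and on $\partial E_0$. By symmetry, every fixed point is a V-state.

The boundaries of the holes carry no stagnation points, since $|V|=r(1+O(\mu))$ there. On $\Gamma$ we have $\gamma_hV=R(1+ih')$. By (17), the zeros of $R$ lie near $\pi/N$ modulo $2\pi/N$, and $R''>0$ there. Since $R$ is even about $\pi/N$, it vanishes exactly at these $N$ points, to second order. By Theorem 1, $\partial D$ is $C^\infty$ and is analytic elsewhere.

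### 4.3. A differential equation in the complex domain

Dilate each V-state by a factor $1+O(\mu)$ so that $z_0=e^{i\pi/N}$ is a stagnation point. We keep the notation $\rho$, $q=\rho^N$ for the new position of the holes. Then

$$\varepsilon=\mu\mathcal P(-1)+O(\mu^2),\qquad F(z)=\mu\mathcal P(z^N)/z+O(\mu^2/d)\quad\text{for }z\in\overline D,\ d\ge3r. \tag{18}$$

Near $\Gamma$ the error in $F$ is $O(\mu^2)$ in $C^3$.

Outside $\Gamma$ put $G=\mathcal C_D/a$. On $\Gamma$ we have $zG-1=O(\mu)$ in $C^5$. By the maximum principle, $G(1/z)$ is a $C^4$-perturbation of the identity of size $O(\mu)$. So $G$ maps the exterior of $\Gamma$, including $\infty$, conformally onto a domain $\mathcal V$ close to the disc. Its inverse $W$ satisfies $vW(v)=1+O(\mu)$ in $C^3$. We extend $W$ to $|v|\le2$ with the same bound and write $W'=\partial W$.

Since $D$ is symmetric about the real axis, $\partial\mathcal V$ is traced by

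$$v(z)=G(\bar z)=z-\overline{V(z)}/a,\qquad z\in\Gamma. \tag{19}$$

Substitute $\bar z=W(v)$ and $\overline V=a(z-v)$ in $V\,dz+\overline V\,d\bar z=0$. We get

$$(v-z)\frac{dv}{dz}=g(z,v),\qquad g(z,v)=\frac{F(z)-\varepsilon W(v)}{aW'(v)} . \tag{20}$$

The function $g$ is holomorphic in $D\times(\mathcal V\setminus\{0\})$. Wherever $\Gamma$ is analytic, with Schwarz function $S$, the function $G\circ S$ continues (19) into $D$ as a holomorphic solution of (20).

We compare $g$ with

$$g_0(z)=-\mu z\big(\mathcal P(\zeta)-\mathcal P(-1)\big)=-\frac\nu N\,\frac{z(1+\zeta)^2}{(\zeta-q)(1-q\zeta)},\qquad\zeta=z^N,\quad\nu=N\mu q\,\frac{1-q}{1+q}.$$

Partial fractions give $dz/g_0=dt/\nu$, where

$$t(z)=q\log\frac\zeta q+\frac{(1+q)^2}{1+\zeta}-(1+q).$$

Let $t_0=(1-q^2)/2+q\log q\in(0,1/2)$. Following the boundary, one sees that $t$ maps the sector $|z|<1$, $0<\arg z<\pi/N$ conformally onto

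$$\{\operatorname{Im}t<\pi q\}\setminus\big(\{\operatorname{Re}t\le-t_0,\ \operatorname{Im}t\le0\}\cup[-t_0,0]\big).$$

The circular arc goes to the vertical half-line. The point $\rho$ goes to $0$ and is a double zero of $t$. The radius $L$ from $0$ to $z_0$ goes to the line $\operatorname{Im}t=\pi q$, traversed from left to right.

The map $t$ extends across the arc by reflection and has a simple pole at $z_0$. The curve $\Gamma$ is tangent to the circle at $z_0$ and is $O(\mu)$-close to it in $C^2$. So its part with $0\le\arg z<\pi/N$ goes to a curve $\operatorname{Re}t=-t_0+O(\mu)$, whose direction is vertical up to $O(\mu)$.

For a large number $K$ set

$$\mathcal N=\{z\in\overline D\setminus\{z_0\}:\ 0\le\arg z\le\pi/N,\ \operatorname{Re}t\ge-1,\ |t|\ge K\nu/2\}.$$

On $\mathcal N$, $|z|$ is bounded below, $|z-\rho|^2\ge K\mu/C$, and $|g_0|$ is comparable to $\mu|z-z_0|^2/|z-\rho|$. For large $K$ the hole $E_0$ lies in the excluded neighborhood $|t|<K\nu/2$ of $\rho$.

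Fix a small absolute constant $\eta>0$. We claim that, for $K$ large and then $\mu$ small,

$$|g(z,v)/g_0(z)-1|+|\nabla g(z,v)|\le\eta\qquad\text{if }z\in\mathcal N,\ |v-z|\le2|g_0(z)|. \tag{21}$$

By (18) and Cauchy's estimates, $\partial_zg=O(\mu/|z-\rho|^2)=O(1/K)$ and $\nabla_vg=O(\mu/|z-\rho|)=O(\sqrt\mu)$. It remains to estimate $g(z,z)-g_0(z)$. This difference is $O(\mu^2/|z-\rho|)$, which suffices away from $z_0$.

Near $z_0$ the difference is $O(\mu^2)$ in $C^2$. On $\Gamma$, both $v(z)-z$ and $g(z,v(z))$ have modulus $(1+O(\mu))|V|$. So $g(z,z)$ vanishes to second order along $\Gamma$ at $z_0$. Its differential at $z_0$ is complex linear, and hence zero. Thus $g(z,z)-g_0(z)=O(\mu^2|z-z_0|^2)$, and (21) is proved. We fix $K$ from now on.

Call a solution of (20) *slow* at $z\in\mathcal N$ if

$$|v-z|\le2|g_0(z)|\qquad\text{and}\qquad|v'-1|\le10\eta .$$

By (20) and (21), a slow solution satisfies the stronger relation

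$$v-z=(1+O(\eta))\,g_0(z). \tag{22}$$

Here and below, the constants in $O(\eta)$ are absolute. The estimates just made show that $|V|=(1+O(\mu))|g_0|$ on $\Gamma$. Also $v'=1+O(\mu)$ there. So the solution (19) is slow on $\Gamma\cap\mathcal N$.

**Lemma 7.** *Let $t$ run over a segment in $t(\mathcal N)$ in the direction $e^{i\phi}$, with $|\phi|\le\pi/4$. A solution that is slow at the initial point continues along the segment and remains slow, as long as $v$ stays in $\mathcal V$.*

*Proof.* Put $p=v'$ and let $s$ be arc length on the segment. Differentiating (20) gives

$$\nu\,\frac{dp}{ds}=e^{i\phi}\,\frac{g_0}g\,p\,\big(g_z+pg_v-p(p-1)\big).$$

When $|p-1|=10\eta$, (21) yields

$$\frac\nu2\,\frac d{ds}|p-1|^2\le-\frac12|p-1|^2+3\eta|p-1|<0 .$$

So the second condition is preserved, and (22) preserves the first. By (22), $v\ne z$, so the equation remains regular. $\square$

### 4.4. Two slow solutions

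Put $t_*=K\nu$ and $t_\pm=K\nu+\pi q(\pm1+i)$. Let $z_*$ and $z_\pm$ be the corresponding points. Note that $z_\pm\in L$.

*The solution $v_1$.* Continue (19) along all segments of direction $e^{i\pi/4}$ from $t(\Gamma)$ to $t(L)$ on which $\operatorname{Re}t-\operatorname{Im}t\ge K\nu$. These segments lie in $t(\mathcal N)$. We must check that $v$ stays in $\mathcal V$.

The curve $\partial\mathcal V$ is obtained by moving each $z\in\Gamma$ a distance at most $2|g_0(z)|$, and $g_0'=O(\mu)$ near $\Gamma$. So a slow solution lies in $\mathcal V$ whenever $\operatorname{dist}(z,\Gamma)\ge10|g_0(z)|$. This inequality can fail only on an initial piece of the segment, of length $O(\mu)$.

On that piece $g_0$ points almost along the inner radius. Hence $dv/ds=pg_0e^{i\pi/4}/\nu$ makes an angle close to $\pi/4$ with that radius. Since $\partial\mathcal V$ is $C^1$-close to the circle, $v$ moves strictly into $\mathcal V$.

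Lemma 7 therefore gives a slow holomorphic solution $v_1$ on the union of these segments. This region contains $[t_*,t_+]$ and corresponds, near $z_0$, to the whole part of $D$ in the sector.

Suppose that $\Gamma$ is analytic at $z_0$. Then $v_1=G\circ S$ near $z_0$. Since $D$ is symmetric about $L$, the quotient $v_1(z)/z$ is real for $z\in L$ near $z_0$. By analytic continuation along $L$,

$$\Gamma\text{ analytic at }z_0\quad\Longrightarrow\quad v_1(z_+)\in e^{i\pi/N}\mathbb R. \tag{23}$$

*The solution $v_2$.* Start at $z_-$ with the value $v_2=z_-+g_0(z_-)$. By (21) this solution is slow. Continue it along $[t_-,t_+]$, and from there in the direction $e^{-i\pi/4}$ over the triangle with vertices $t_-,t_+,t_*$. The corresponding points $z$ stay away from $\Gamma$, so Lemma 7 applies.

The initial value lies on the line through $L$, and (20) is invariant under reflection in that line. Hence

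$$v_2(z_+)\in e^{i\pi/N}\mathbb R. \tag{24}$$

Both solutions are defined along $[t_*,t_+]$. The following lemma shows that they are different.

**Lemma 8.** *For all small $\mu$ and every fixed point, $\operatorname{Re}(v_1-v_2)(z_*)<0$.*

*Proof.* Suppose that this fails along a sequence with $\mu\to0$. Put

$$\ell=\rho\sqrt{\mu/N},\qquad z=\rho+\ell Z,\qquad v_j=\rho+\ell Y_j .$$

By (18), for bounded $Z$ and $Y$ with $z\in\mathcal N$, both $g/\ell$ and $g_0/\ell$ tend to $-1/Z$, and $t/\nu\to-Z^2/2$.

The segments along which $v_1$ and $v_2$ arrive at $t_*$ thus converge to two curves ending at $Z_*=i\sqrt{2K}$. They come from infinity with arguments $\pi/8$ and $7\pi/8$, respectively. Along a subsequence, $Y_1$ and $Y_2$ converge on these curves to solutions of

$$(Y-Z)\frac{dY}{dZ}=-\frac1Z,\qquad\text{with}\quad Y-Z=-\frac{1+O(\eta)}Z. \tag{25}$$

Differentiation shows that this equation has the first integral

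$$\mathcal J(Z,Y)=\frac{e^{-Y^2/2}}Z+\int_0^Ye^{-s^2/2}\,ds .$$

Letting $Z\to\infty$ along the two curves, we find $\mathcal J(Z,Y_1)=\sqrt{\pi/2}$ and $\mathcal J(Z,Y_2)=-\sqrt{\pi/2}$.

On the segment joining $Y_2(Z_*)$ to $Y_1(Z_*)$, (25) gives

$$\partial_Y\mathcal J(Z_*,Y)=e^{-Y^2/2}\,\frac{Z_*-Y}{Z_*}=-\frac{e^{K+1}}{2K}\big(1+O(\eta+1/K)\big).$$

Therefore

$$(Y_1-Y_2)(Z_*)=-2\sqrt{2\pi}\,Ke^{-K-1}\big(1+O(\eta+1/K)\big).$$

This number has negative real part, a contradiction. $\square$

### 4.5. End of the proof of Theorem 2

Let $\delta=v_1-v_2$ along $[t_*,t_+]$. Subtracting the two equations (20) and using (21), we get $(v_1-z)\delta'=-(v_2'+O(\eta))\delta$. By Lemma 8, $\delta$ never vanishes. By (22),

$$\frac{\delta'}\delta=-\frac{1+O(\eta)}{g_0}.$$

Choose $\arg\delta(z_*)\in(\pi/2,3\pi/2)$ and define

$$\Theta=\arg\delta(z_*)+\operatorname{Im}\int_{z_*}^{z_+}\frac{\delta'}\delta\,dz .$$

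This is an argument of $\delta(z_+)$. Since $dz/g_0=dt/\nu$ and $t_+-t_*=\pi q(1+i)$,

$$\Theta=-\frac{\pi(1+q)}{N(1-q)\mu}\,(1+O(\eta))+O(1). \tag{26}$$

The function $\Theta$ is continuous on $\mathcal F$. Indeed, it is obtained by solving a regular differential equation along finitely many compact paths, and the coefficients, paths and initial values depend continuously on the fixed point.

For small $\mu_0$, (26) shows that the values of $\Theta$ at $\mu=\mu_0/10$ differ from those at $\mu=\mu_0$. As $\mathcal F$ is connected, it contains a V-state with $\Theta\notin\pi/N+\pi\mathbb Z$. For this V-state $\delta(z_+)\notin e^{i\pi/N}\mathbb R$.

By (23) and (24), $\Gamma$ is not analytic at $z_0$. By symmetry it is not analytic at any of its $N$ stagnation points. The other assertions were proved in 4.2. $\square$

**Remark.** Theorem 1 is local. It applies to any $C^{1+\alpha}$ interface between two constant vorticities in a planar flow with continuous velocity that is steady in a rotating or translating frame. Our proofs do not cover interfaces that are merely $C^1$, nor do they determine the least number of holes for which analyticity can fail.
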